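# The Homotopy Groups of the Space of Dirac-Minimal Metrics on Surfaces of Large Genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ammann and Dahl proved that the space of Dirac-minimal metrics on a closed connected spin surface is connected. We determine its homotopy groups in a range of degrees that tends to infinity with the genus. They are those of $\mathrm U/\mathrm{Sp}$ if the spin structure bounds, and those of $\mathrm{SU}/\mathrm{Sp}$ otherwise. An analogous result holds for every bound on the number of harmonic spinors. It implies that in large genus the loci of theta characteristics with many sections are irreducible of the expected codimension, even in Teichmüller space.

## 1 Introduction

For a closed connected spin manifold $M$, let $\mathcal R(M)$ be the space of smooth Riemannian metrics, and let $\mathcal R_{\rm inv}(M)$ consist of those with invertible Dirac operator. If the latter space is non-empty, Hitchin's index difference [Hi] gives maps
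$$\pi_k(\mathcal R_{\rm inv}(M))\to \mathrm{KO}_{k+\dim M+1}(\mathrm{pt}).$$
They are often non-trivial, see for example [BERW, CSS]. It is natural to ask whether they detect all the topology of $\mathcal R_{\rm inv}(M)$. Ammann and Dahl [AD] settled the case $k=0$ in dimensions $2$ and $4$ by proving connectedness. For surfaces and $k=1$, Lockman [Lo] showed that the index difference is non-zero in genus at least $3$ and surjective in genus at least $5$.

We answer the question for surfaces of large genus. Surfaces are special because the number of harmonic spinors depends only on a point of Teichmüller space. There are thus only finitely many parameters with which to deform a family of metrics, and the problem becomes one about special subvarieties of the moduli space of curves.

From now on, $M$ is a closed connected spin surface of genus $\gamma$. Let $h(g)$ be the quaternionic dimension of the space of harmonic spinors of the metric $g$. Its parity is the index $\alpha(M)\in\mathbb Z/2$. The space of *Dirac-minimal* metrics is $\mathcal R_{\min}(M)=\{g\mid h(g)\le 1\}$. A map is *$n$-connected* if it is bijective on $\pi_k$ for $k<n$ and surjective on $\pi_n$.

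**Theorem 1.1.** *Let $n\ge2$ and $\gamma\ge72(n+1)^4$.*

(a) *If $\alpha(M)=0$, the index difference*
$$\mathcal R_{\min}(M)=\mathcal R_{\rm inv}(M)\to\Omega^{\infty+3}\mathrm{KO}\simeq \mathrm U/\mathrm{Sp}$$
*is $n$-connected. In particular, $\pi_k(\mathcal R_{\rm inv}(M))\cong \mathrm{KO}_{k+3}(\mathrm{pt})$ for $k<n$.*

(b) *If $\alpha(M)\neq0$, there is an $n$-connected map $\mathcal R_{\min}(M)\to \mathrm{SU}/\mathrm{Sp}$.*

**Remarks 1.2.**

1. In case (a), the groups $\pi_1,\pi_2,\dots$ are $\mathbb Z,0,0,0,\mathbb Z,\mathbb Z/2,\mathbb Z/2,0$, repeated with period $8$ throughout the range. In case (b), the first $\mathbb Z$ is replaced by $0$.
2. A condition on the genus is necessary. For $\gamma\le2$, all metrics are minimal [Hi]. For $\gamma=3$ and $\alpha(M)=0$, the non-minimal metrics form infinitely many components of the hyperelliptic locus in Teichmüller space, so $H_1(\mathcal R_{\rm inv}(M))$ has infinite rank.
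3. The maps are never weak equivalences, since for $\gamma\geq 2$ the space $\mathcal R_{\min}(M)$ is homotopy equivalent to a manifold of dimension $6\gamma-6$. The optimal range is therefore at most linear in $\gamma$. We do not expect our range to be sharp.

Theorem 1.1 is a special case of a statement about all the level sets of $h$. Throughout, $r\ge0$ is an integer of parity $\alpha(M)$. A superscript $\le r$ denotes the subset on which $h$, or the corank of a bilinear form, is at most $r$. Let $\mathrm{Skew}_m$ be the space of skew-symmetric complex $m\times m$ matrices. Let $\mathrm{Skew}^{\le r}_\infty$ be the colimit of the spaces $\mathrm{Skew}_m^{\le r}$, $m\equiv r \bmod 2$, under block sum with $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

**Theorem 1.3.** *Let $n\ge2$ and $\gamma\ge72(n+1)^4$. For every $r$, the index difference of Section 2.2 defines an $n$-connected map $\mathcal R^{\le r}(M)\to\mathrm{Skew}_\infty^{\le r}$.*

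This has consequences in algebraic geometry. On a Riemann surface, the spin structure is a theta characteristic $\theta$, and $h=h^0(\theta)$. Let $\mathcal T$ be the Teichmüller space of $M$, and let $\mathcal S_\gamma=\mathcal S^+_\gamma\amalg\mathcal S^-_\gamma$ be the moduli space of even and odd spin curves.

**Corollary 1.4.**

(a) *Let $r\ge2$ and $\gamma\ge72(r^2-r+1)^4$. Then $\{h\ge r\}\subset\mathcal T$ is an irreducible analytic set of codimension $\binom r2$. The same holds for its image in $\mathcal S_\gamma$.*

(b) *Let $n\ge2$ and $\gamma\ge72(n+1)^4$. In degrees less than $n$, the complement of the theta-null divisor $\{h>0\}$ in $\mathcal S_\gamma^+$ has rational cohomology $\mathbb Q[\kappa_2,\kappa_4,\kappa_6,\dots]$.*

Harris [Ha] proved that every component of $\{h\ge r\}$ has codimension at most $\binom r2$. Teixidor i Bigas [Te] proved equality for small $r$, and irreducibility in moduli space for $r=2$. Following work of Farkas [Fa], Benzo [Be] constructed, for every $r$ and large $\gamma$, one component of codimension $\binom r2$. Part (a) shows that for sufficiently large $\gamma$ there is no other component.

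The global ingredient of the proof is a Lefschetz theorem for the compactification $\overline{\mathcal S}_\gamma$. A *tail* of a stable curve is a connected subcurve without marked points which meets the rest of the curve in exactly one node. *Admissible* complexes are defined in Section 2.3. They include the derived direct images of arbitrary local systems on Zariski open subsets.

**Theorem 1.5.** *Let $a\ge2$, $n\ge1$ and $\gamma\ge2n^2(a+2)$. Fix smooth pointed spin curves $Y^+$ and $Y^-$ of genus $a$, one even and one odd. Let $G\subset\overline{\mathcal S}_\gamma$ be the closed set of curves having $Y^+$ or $Y^-$ as a tail. Then, for every admissible complex $K$, the restriction*
$$H^i(\overline{\mathcal S}_\gamma,K)\to H^i(G,K)$$
*is injective for $i<n$ and bijective for $i<n-1$.*

We apply this to tails with many harmonic spinors, whose deformations realize all small skew forms on the space of these spinors. Near a surface with such a tail, Theorem 1.3 holds locally. Theorem 1.5 turns this local statement into a global one.

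The article is organized as follows. Section 2 fixes notation and collects facts on skew forms and constructible complexes. Section 3 constructs the tails and proves the local statement. Theorem 1.5 is proved in Section 4, and the other results in Section 5.

## 2 Notation and preliminaries

### 2.1 Harmonic spinors and theta characteristics

Assume $\gamma\ge2$. By [EE], the projection $\mathcal R(M)\to\mathcal T$ is a trivial bundle with contractible fibre. We fix a smooth section. It restricts to homotopy equivalences $\mathcal T^{\le r}\to\mathcal R^{\le r}(M)$.

The Dirac operator corresponds to the skew form $B(\varphi,\psi)=\int\varphi\,\bar\partial\psi$ on sections of $\theta$. Its kernel is $H^0(\theta)$. A Beltrami differential $\mu$ changes $\bar\partial$ into $\bar\partial-\mu\partial-\frac12(\partial\mu)$. Up to a non-zero constant, the variation of $B$ on its kernel is therefore
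$$\int\mu\,W(\varphi,\psi),\qquad W(\varphi,\psi)=\varphi\,\partial\psi-\psi\,\partial\varphi. \tag{2.1}$$
Here $W\colon\Lambda^2H^0(\theta)\to H^0(\omega^2)$ is the Gaussian map, and $\omega$ is the canonical bundle; compare [Fa].

We call a family of spin curves *transverse* at a point if (2.1) maps the tangent space of the base onto $\Lambda^2H^0(\theta)^*$. A versal family is transverse exactly when $W$ is injective. This is automatic for $h=2$, so $\{h=2\}$ is a smooth hypersurface in $\mathcal T^{\le2}$.

We use the standard dimension bound for strata of differentials, see [FP]:

> $(*)$ The curves in $\mathcal M_{\gamma,\ell}$ carrying a meromorphic differential with prescribed orders at the marked points, and with no other zeros or poles, form a set of dimension at most $2\gamma-2+\ell$.

This bound and the next lemma hold in every genus.

**Lemma 2.1.** *Let $\rho\le k$. The locus in $\mathcal M_{\gamma,k}$ where some square root $\theta$ of $\omega(x_1+\dots+x_\rho)$ has $h^0(\theta)\ge m$ has codimension at least $m-1-\rho/2$.*

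*Proof.* A divisor $Q\in|\theta|$ has degree $\gamma-1+\rho/2$, and $2Q-\sum_{i\le\rho} x_i$ is canonical. By $(*)$, the pairs consisting of a pointed curve and such a $Q$ form a set of dimension at most $3\gamma-3+k+\rho/2$. Over the locus in question, its fibres have dimension at least $m-1$. ∎

We use Cornalba's compactification $\overline{\mathcal S}_\gamma$ and its pointed version [Co, Ja]. These are smooth proper Deligne–Mumford stacks with two connected components. A point consists of a stable curve in which some nodes, called exceptional, have been blown up, together with a line bundle $\theta$. This bundle has degree one on each exceptional component. On the union $\widetilde X$ of the other components, it is a square root of $\omega_{\widetilde X}$. Separating nodes are always exceptional. Charts are obtained from those of $\overline{\mathcal M}_\gamma$ by taking square roots of the smoothing parameters of the exceptional nodes.

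### 2.2 Skew Fredholm forms and the index difference

Identify the spinor bundles of all metrics with that of a fixed metric $g_0$, as in [AD]. Then the forms $B_g$ are skew Fredholm forms on one complex Hilbert space $\mathcal H$, the $H^{1/2}$-sections of $\theta$. Let $\mathcal F$ be the space of all such forms, with the norm topology. It is a model for $\Omega^{\infty+2}\mathrm{KO}$, and its subspace of non-degenerate forms is contractible [AS].

Let $\mathcal P^{\le r}$ be the space of paths in $\mathcal F$ from $B_{g_0}$ to $\mathcal F^{\le r}$. The *index difference* is the map
$$\mathcal R^{\le r}(M)\to\mathcal P^{\le r},\qquad g\mapsto\big(\tau\mapsto B_{(1-\tau)g_0+\tau g}\big).$$
For $r=0$ and $g_0\in\mathcal R_{\rm inv}(M)$, we have $\mathcal P^{\le0}\simeq\Omega\mathcal F$, and this is Hitchin's map.

Let $\mathcal A\subset\mathcal F$ be the affine space of compact perturbations of $B_{g_0}$.

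**Lemma 2.2.** *Straight paths give a weak equivalence $\mathcal A^{\le r}\to\mathcal P^{\le r}$. Under it, the index difference on $\mathcal T^{\le r}$ is represented by the restriction of a smooth map $\Phi\colon\mathcal T\to\mathcal A$, which is congruent to $B$ by a smooth family of automorphisms of $\mathcal H$.*

*Proof.* We use Moser's trick. Let $B_\tau$ be a path starting at $B_{g_0}$, depending smoothly on $\tau$ and on finitely many further parameters. Regard forms as operators $\mathcal H\to\mathcal H^*$. By a partition of unity, choose smooth inverses $P_\tau$ of $B_\tau$ modulo compact operators. Solve
$$\dot S=-\tfrac12P\dot BS,\qquad S_0=1.$$
Since $P^{\mathsf T}+P$ is compact, so is the derivative of $S^{\mathsf T}BS$. Thus $S_{\lambda\tau}^{\mathsf T}B_\tau S_{\lambda\tau}$, for $\lambda\in[0,1]$, deforms the given paths into paths in $\mathcal A$ without changing coranks. Paths in $\mathcal A$ remain there, because for them $S-1$ is compact.

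Continuous families can be smoothed, and $\mathcal A$ is convex. This proves the first assertion. For the second, apply the construction to the paths that define the index difference, with parameter space $\mathcal T$. ∎

A *slice of size $m$* is a holomorphic map $\sigma\colon\mathbb B\to\mathcal T$, defined on a ball about $0$ in $\mathrm{Skew}_m$, which is transverse at $0$ and satisfies $h(\sigma(A))=\operatorname{corank}A$.

**Lemma 2.3.** *We have $\mathcal A^{\le r}\simeq\mathrm{Skew}_\infty^{\le r}$. For a slice $\sigma$ of size $m$, the map $\Phi\sigma\colon\mathbb B^{\le r}\to\mathcal A^{\le r}$ is $2m$-connected.*

*Proof.* In $\mathrm{Skew}^{\le r}_{m+2}$, the matrices with vanishing first row have complex codimension $m+1$. The first row fibres their complement over $\mathbb C^{m+1}\setminus\{0\}$, with fibre $\mathbb C^m\times\mathrm{Skew}_m^{\le r}$. Hence $\mathrm{Skew}_m^{\le r}\to\mathrm{Skew}_\infty^{\le r}$ is $2m$-connected.

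In a suitable basis, a form in $\mathcal A$ of corank $m$ is $0\oplus J$, where $J$ is a sum of standard $2\times2$ blocks. Finite matrices are dense among compact ones. By finite-dimensional approximation [Pa], the resulting inclusion $\mathrm{Skew}_\infty^{\le r}\to\mathcal A^{\le r}$ is a homotopy equivalence.

Choose such a basis for $\Phi\sigma(0)$. Shrinking $\mathbb B$ does not change the homotopy type of $\mathbb B^{\le r}$. After shrinking, block elimination deforms $\Phi\sigma(A)$ to $\Psi(A)\oplus J$ without changing coranks, where $\Psi$ is the Schur complement. By transversality, $\Psi$ is a local diffeomorphism of $\mathrm{Skew}_m$ at $0$. It preserves coranks. Small balls and their images under $\Psi$ are mutually cofinal, so $\Psi\colon\mathbb B^{\le r}\to\mathrm{Skew}_m^{\le r}$ is a weak equivalence. ∎

### 2.3 Constructible complexes

An *orbifold* is a smooth separated Deligne–Mumford stack of finite type over $\mathbb C$, with its classical topology. We call a morphism *affine* if its map of coarse spaces is affine. Examples are proper quasi-finite morphisms and inclusions of complements of divisors.

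Our complexes of sheaves of abelian groups are bounded below and weakly constructible. This means that their cohomology sheaves are locally constant along an algebraic stratification. The stalks need not be finitely generated. We call $K$ *admissible* if its local cohomology sheaves satisfy
$$\mathcal H^i_Z(K)=0\quad\text{for } i<\operatorname{codim}Z \tag{2.2}$$
for all locally closed analytic subsets $Z$ of all charts. Equivalently, $K\in{}^pD^{\ge\dim X}(X)$ for the middle perversity. Pull-backs of $K$ are again denoted by $K$.

We need the following standard facts; see [Sc, Chapter 6] and [MS, Sections 2 and 3] for the weakly constructible setting.

* **(A1)** Local systems are admissible. Admissibility is preserved by extensions, by the shift $[-1]$, by tensoring with local systems of finitely generated free groups, by $Rj_*$ for Zariski open embeddings $j$, and by pull-back along any morphism of orbifolds.
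* **(A2)** Let $f\colon X\to Y$, put $e=\dim X-\dim Y$, and let $K$ be admissible on $X$. If $f$ is proper with fibres of dimension at most $e$, then $Rf_*K$ is admissible. If $f$ is affine, then $Rf_!K[e]$ is admissible (Artin–Grothendieck).
* **(A3)** Suppose that a manifold $X$ has a smooth exhaustion function whose Levi form has at least $e$ positive eigenvalues everywhere. Then $H^i_c(X,K)=0$ for admissible $K$ and $i<e$.

For the assertion on pull-backs, factor the morphism through its graph and use that restriction to a hypersurface lowers perverse degrees by at most one. The references treat bounded complexes on varieties. Truncation in high degrees removes the boundedness assumption. The statements pass to orbifolds because the direct image to the coarse space is locally a finite direct image followed by derived invariants of a finite group. Both operations preserve lower bounds on degrees.

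The local cohomology triangle and (2.2) give one more fact.

* **(A4)** Suppose that $K$ is admissible and that $\mathcal H^i(K)=0$ for all $i\le n$ outside a closed analytic set of codimension greater than $n$. Then this vanishing holds everywhere.

We use the same terminology on $\mathcal T$, for stratifications pulled back from $\mathcal S_\gamma$. Let $q\colon\mathcal T\to\overline{\mathcal S}_\gamma$ be the natural map. *If $F$ is admissible on $\mathcal T$, then $Rq_*F$ is admissible.* Indeed, over a small chart of $\mathcal S_\gamma$ it is a product of admissible complexes, all constructible for one Whitney stratification, and local cohomology commutes with products. Now apply (A1) to $\mathcal S_\gamma\subset\overline{\mathcal S}_\gamma$.

For an orbifold $X$, define
$$\nu(X)=\sup\{n\mid H^i_c(X,K)=0\text{ for all } i<n\text{ and all admissible }K\}.$$
This is a variant of the cohomological dimensions studied in connection with Looijenga's conjecture on $\mathcal M_\gamma$; see [Mo, RV].

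**Lemma 2.4.**

(a) *We have $\nu(X)\ge0$. If $X$ is stratified by orbifolds $X_j$, then $\nu(X)\ge\min_j\nu(X_j)$.*

(b) *If $X\to Y$ is affine, then $\nu(X)\ge\nu(Y)+\dim X-\dim Y$. If it is smooth and proper, then $\nu(X)\ge\nu(Y)$.*

(c) *If $X\to Y$ is a finite Galois covering or a projectivized vector bundle, then $\nu(Y)\ge\nu(X)$.*

(d) *Let $\nu(X)\ge i$. Then $\nu(X\times Y)\ge i$, and each non-zero class in $H^i_c(X\times Y,K)$, with $K$ admissible, is non-zero on some $X\times\{y\}$.*

(e) *Let $Y=\overline Y\setminus Z$, where $\overline Y$ is a proper orbifold and $Z$ is a closed algebraic subset meeting each component. Then $\nu(X\times Y)\ge\nu(X)+1$.*

*Proof.* Part (a) follows from the long exact sequence for compact supports, and (b) from (A2). Part (c) follows from the Hochschild–Serre spectral sequence and the projective bundle formula. In (d), base change gives $R^l\mathrm{pr}_{Y!}K=0$ for $l<i$. Hence the lower cohomology vanishes, and $H^i_c(X\times Y,K)=H^0_c(Y,R^i\mathrm{pr}_{Y!}K)$.

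For (e), let $i=\nu(X)$ and $y\in Y$. Map a smooth connected projective curve to $\overline Y$ so that it passes through $y$ and meets $Z$. The preimage $C$ of $Y$ is affine and is proper over $Y$. Restriction to $X\times\{y\}$ factors through $H^i_c(X\times C,K)$, which vanishes by (b). Now use (d). ∎

### 2.4 Moduli of smooth curves

**Proposition 2.5.** *We have $\nu\big(\prod_v\mathcal M_{\gamma_v,k_v}\big)\ge\frac12\sum_v\gamma_v$.*

*Proof.* Factors with $\gamma_v\le1$ have affine coarse spaces of dimension at least $\gamma_v$. Forgetting a marked point is affine, unless it is the last one, in which case it is smooth and proper. By Lemma 2.4(b), we may thus assume $\gamma_v\ge2$ and $k_v=0$.

By Lemma 2.4(a) and (c), we may replace each factor by a stratum of its projectivized Hodge bundle, with a level structure. Such a stratum has dimension at least $2\gamma_v-1$. Mondello [Mo, proof of Theorem C] constructs an exhaustion function on it whose Levi form has at most $\gamma_v$ non-positive eigenvalues. Locally this function is the logarithm of the area plus a continuous strictly plurisubharmonic function, so Richberg's theorem allows us to take it smooth. The sum of these functions has at least $\sum_v(\gamma_v-1)$ positive eigenvalues, and (A3) applies. ∎

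## 3 Harmonic spinors on degenerating surfaces

In this section we fix $n\ge2$ and put
$$d=2n+1,\qquad s=5n+3,\qquad N=s+n,\qquad a=N^2+N+1. \tag{3.1}$$

### 3.1 Boundary values

We use a Hilbert space version of Mumford's description of $H^0(\theta)$ as an intersection of isotropic subspaces [Mu]; see also [Se].

Let $H$ be the space of $L^2$-spinors $\varphi=\sum_k\varphi_kw^k\sqrt{dw}$ on the unit circle. Write $H_{\ge k}$ for the closed span of the modes of exponent at least $k$, and $\varphi=\varphi_{<k}+\varphi_{\ge k}$ for the corresponding decomposition. The symmetric form
$$\beta(\varphi,\psi)=\frac1{2\pi i}\oint\varphi\psi=\sum_k\varphi_k\psi_{-1-k}$$
is non-degenerate. A subspace is *Lagrangian* if it equals its annihilator. The Lagrangians form a complex Banach manifold $\mathrm{Lag}$, topologized by the norm distance of orthogonal projections.

Suppose that the circle separates a closed spin Riemann surface. By Cauchy's theorem and Serre duality, the boundary values of holomorphic spinors on the two sides are Lagrangians. They form a Fredholm pair with intersection $H^0(\theta)$. They depend holomorphically on Beltrami differentials supported away from the circle. All this also applies to a finite union of circles.

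**Lemma 3.1.** *Let $(\Lambda_0,\Lambda_0')$ be a Fredholm pair of Lagrangians with intersection $E$. Near this pair there is a holomorphic map $\Psi$ to $\Lambda^2E^*$ with $\ker\Psi(\Lambda,\Lambda')\cong\Lambda\cap\Lambda'$. At a zero of $\Psi$, its derivative is*
$$\dot\Psi(\varphi,\psi)=\beta(\dot\varphi-\dot\varphi',\psi),\qquad\varphi,\psi\in\Lambda\cap\Lambda', \tag{3.2}$$
*where $\varphi(\tau)\in\Lambda(\tau)$ and $\varphi'(\tau)\in\Lambda'(\tau)$ are any differentiable curves through $\varphi$.*

*Proof.* Choose an isotropic complement $E'$ of $\Lambda_0+\Lambda'_0=E^\perp$. Let $\pi\colon H\to E$ be the projection with kernel $E'^\perp$. The map
$$\Lambda\times\Lambda'\to E\times H/E',\qquad(\varphi,\varphi')\mapsto(\pi\varphi,\varphi-\varphi')$$
is invertible at the given pair, and hence nearby. Let $(\varphi_e,\varphi'_e)$ be the preimage of $(e,0)$, and put $\Psi(e,f)=\beta(\varphi_e-\varphi_e',f)$. Since $\pi\varphi_f=\pi\varphi'_f=f$, we may replace $f$ on the right by $\varphi_f$ or by $\varphi_f'$. Therefore
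$$\Psi(e,f)+\Psi(f,e)=\beta(\varphi_e,\varphi_f)-\beta(\varphi_e',\varphi_f')=0.$$
The map $e\mapsto\varphi_e$ identifies $\ker\Psi$ with $\Lambda\cap\Lambda'$. Differentiation gives (3.2). Other choices of curves change $\dot\varphi$ and $\dot\varphi'$ by elements of $\Lambda$ and $\Lambda'$, which annihilate $\psi$. ∎

If one of the Lagrangians comes from a bordered surface and is varied by a Beltrami differential supported in the interior, then Stokes' theorem identifies (3.2) with a non-zero multiple of (2.1).

### 3.2 The choice of tails

Curves of the following kind are closely related to those constructed in [Be]. We give a direct construction.

**Lemma 3.2.** *There are smooth spin curves $Y^+$ and $Y^-$ of genus $a$, one even and one odd, with $h\ge N$ and with injective Gaussian map.*

*Proof.* Take $N$ odd elliptic curves and one further elliptic curve of either parity. Join each pair of them by two necks, given in local coordinates by
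$$zw=\varepsilon^2,\qquad\sqrt{dz}=i\varepsilon w^{-1}\sqrt{dw}. \tag{3.3}$$
Each neck has its own parameter $\varepsilon$. If all parameters are non-zero, the result is a smooth curve of genus $N(N+1)+1=a$.

The boundary values of holomorphic spinors on a neck are those of $f(z)\sqrt{dz}+g(w)\sqrt{dw}$, with $f$ and $g$ in the Hardy space. They form a Lagrangian which is holomorphic in $\varepsilon$, also at $\varepsilon=0$.

Apply Lemma 3.1 to the necks and their complement, at the point where all parameters vanish. The space $E$ has a basis consisting of one nowhere vanishing spinor $e_j$ on each odd elliptic curve. By (3.2), the derivative of $\Psi$ with respect to a neck parameter is $i\big(f_1(0)g_2(0)-g_1(0)f_2(0)\big)$. Thus, for $j<k$,
$$\Psi(e_j,e_k)=c_{jk}\varepsilon_{jk}+c'_{jk}\varepsilon'_{jk}+\text{higher order terms},\qquad c_{jk},c'_{jk}\ne0.$$
So $\Psi$ is a submersion near $0$, and the germ of its zero set is not contained in a coordinate hyperplane. A general nearby zero gives a smooth curve with $h=\dim E\in\{N,N+1\}$ at which the family is transverse. ∎

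We fix these curves, and mark a general point $y$ on each. Then $h^0(\theta(-sy))=h^0(\theta)-s$. Riemann–Roch gives
$$H^0(\theta(sy))=H^0(\theta),\qquad h^0(\theta(-sy))\ge n. \tag{3.4}$$

### 3.3 A uniform estimate

The curve to which the tail is attached may itself be nodal, and may carry harmonic spinors. The next lemma controls what the tail sees of that curve. It is essential that $s$ does not depend on its genus.

**Lemma 3.3.** *For every $\gamma'\ge2$, there is a closed algebraic subset $Z\subset\overline{\mathcal M}_{\gamma',1}$ of codimension greater than $n$ with the following property. Let $(X,p,\theta)$ be a stable pointed spin curve not lying over $Z$, and let $X_t$ be its versal family. Then there are a constant $C$ and a fibrewise coordinate $z$ centred at $p$, with range $\{|z|<2\}$, such that*
$$\|\varphi_{\ge s}\|\le C\|\varphi_{<s}\| \tag{3.5}$$
*whenever $t$ is small, $X_t$ is smooth, and $\varphi$ is a holomorphic spinor on $X_t\setminus\{|z|\le1/2\}$. The norms are taken on $|z|=1$.*

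*Proof.* **Step 1: the set $Z$.** We let $Z$ be the closure of the union of three sets.

The first consists of the curves with more than $n$ nodes.

The second consists of the curves with $e\le n$ nodes which admit a spin structure with $h^0(\widetilde X,\theta)>d$. Apply Lemma 2.1 to the components of the normalization. There are at most $e+1$ of them, and their numbers $\rho$ add up to at most $2e$. The codimension in $\overline{\mathcal M}_{\gamma',1}$ is therefore at least $e+(d+1)-(e+1)-e\ge n+1$.

The third consists of the smooth pointed curves with a canonical divisor of the form $2sp+2Q-2D$, where $Q$ and $D$ are effective and $\deg D=d$. Here $\deg Q=\gamma'-1+d-s$, so at most $\gamma'+2d-s$ points are involved. By $(*)$, the codimension is at least $s-2d=n+1$.

**Step 2: sections with prescribed poles.** Let $X$ not lie over $Z$. For an effective divisor $D$ of smooth points of $X$ lying on $\widetilde X$, the space $H^1(X,\theta(D))$ is dual to $H^0(\widetilde X,\theta(-D))$. It thus vanishes for some $D$ of degree $d$ which avoids $p$. Extend $D$ over the family, and choose the coordinate disc disjoint from it. Shrink the base so that no fibre lies over $Z$ and the spaces $H^0(X_t,\theta(D))$ form a trivial bundle of rank $d$. We claim that, for small $t$,
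$$\|\psi\|\le C\|\psi_{<s}\|\qquad\text{for all }\psi\in H^0(X_t,\theta(D)). \tag{3.6}$$

Write the section with coordinates $v\in\mathbb C^d$ as $f(t,v,z)\sqrt{dz}$, where $f=\sum_kf_k(t,v)z^k$. Consider a holomorphic arc $(t(\tau),v(\tau))$ such that $X_{t(\tau)}$ is smooth and $v(\tau)\ne0$ for $\tau\ne0$. Along it, $f=\tau^c(u(z)+O(\tau))$ with $u\not\equiv0$. Let $l$ be the order of $u$ at $0$. We show that $l<s$ by merging zeros, which reverses the usual surgery of breaking up a zero [KZ].

On a small disc, choose a coordinate $\zeta$ with $u^2dz=d(\zeta^{2l+1})$. Let $\eta_\tau=\tau^{-2c}\psi_\tau^2$, where $\psi_\tau$ is the section given by the arc. On a fixed annulus in this disc,
$$\zeta_\tau=\Big(\int_0^\zeta\eta_\tau\Big)^{1/(2l+1)}$$
is a coordinate for small $\tau$. It depends holomorphically on $\tau$, and $\zeta_0=\zeta$. Cut out the disc and glue in a standard disc by means of $\zeta_\tau$. This gives a new family of pointed curves with the same central fibre. Its other fibres are smooth. On them, $\eta_\tau$ extends as $d(\zeta_\tau^{2l+1})$, and has a divisor $2lp+2Q-2D$ with $Q$ effective. If $l\ge s$, the central fibre would lie over $Z$. Hence $l<s$.

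It follows that the ideal $(f_0,\dots,f_{s-1})$ has the same order as $f$ along every such arc. By Hironaka's theorem, there is a proper modification of a neighbourhood of $(t,v)=(0,0)$ on which this ideal is locally generated by a monomial. Testing on general arcs transverse to the components of its divisor shows that the monomial divides $f$. The quotient is holomorphic and thus locally bounded. Properness gives $|f|\le C\max_{k<s}|f_k|$ for $|z|\le1$ and small $(t,v)$. Since $f$ is linear in $v$, this proves (3.6).

**Step 3: arbitrary spinors.** Since $H^1(X_t,\theta(D))=0$, Cartan's Theorem B provides sections $k_t(\cdot,z')$ of $\theta(D+z')$ which are holomorphic in $(t,z')$ and have residue one at $z'$. On the coordinate disc,
$$k_t(z,z')=\Big(\frac1{z-z'}+\text{a holomorphic function of }(t,z,z')\Big)\sqrt{dz}.$$
Integrating this kernel against $\varphi_{<0}$ gives a section $\chi$ of $\theta(D)$ outside $\{|z|\le 1/2\}$, with $\chi_{<0}=\varphi_{<0}$ and $\|\chi\|\le C\|\varphi_{<0}\|$. Then $\psi=\varphi-\chi$ belongs to $H^0(X_t,\theta(D))$, and (3.5) follows from (3.6). ∎

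### 3.4 The local model

A *box of size $m$* is a local homeomorphism $O\times\mathbb B\to\mathcal T$, with $O$ a manifold, whose restriction to every $\{o\}\times\mathbb B$ is a slice of size $m$. Assume $\gamma\ge a+2$, and let $G\subset\overline{\mathcal S}_\gamma$ be the locus of curves having one of the tails fixed in Section 3.2.

**Proposition 3.4.** *Let $F$ be an admissible complex on $\mathcal T$. Suppose that $H^i(O\times\mathbb B,F)=0$ for all $i\le n$ and all boxes of size at least $n$. Then $\mathcal H^i(Rq_*F)$ vanishes along $G$ for $i\le n$.*

*Proof.* Consider a point of $G$, obtained by attaching $Y=Y^\pm$ to a stable pointed spin curve $(X,p)$. Deforming $(X,p)$ sweeps out a smooth branch of $G$, on which $Rq_*F$ is admissible. By (A4), we may assume that $(X,p)$ does not lie over the set $Z$ of Lemma 3.3.

Take $X_t$ and $z$ as in that lemma. Choose a coordinate $w$ at $y$. Represent the versal family $Y_u$, $u\in T_Y$, of $(Y,y)$ by Beltrami differentials supported outside $\{|w|\le2\}$. Joining $X_t$ to $Y_u$ by the neck (3.3) gives a chart $T\times T_Y$ of $\overline{\mathcal S}_\gamma$, where $T$ has coordinates $b=(t,\varepsilon)$. Let $T^\circ\subset T$ be the subset where the resulting curve is smooth. For $b\in T^\circ$, the two sides of the circle $|w|=1$ define Lagrangians $\Lambda_b$ and $\Lambda'_u$, and $h=\dim(\Lambda_b\cap\Lambda'_u)$.

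We first determine the possible limits of $\Lambda_b$. On the neck,
$$z^k\sqrt{dz}=i\varepsilon^{2k+1}w^{-k-1}\sqrt{dw}.$$
Thus (3.5) implies, now in the coordinate $w$,
$$\|\varphi_{<-s}\|\le C|\varepsilon|^2\|\varphi\|\qquad\text{for }\varphi\in\Lambda_b.$$
Taking annihilators shows that every unit vector of $H_{\ge s}$ has distance at most $C|\varepsilon|^2$ from $\Lambda_b$. Up to an error $O(|\varepsilon|^2)$, the orthogonal projection to $\Lambda_b$ is therefore $0$ on the modes below $-s$ and $1$ on $H_{\ge s}$. Only finitely many modes remain. Consequently, as $b\to0$, the Lagrangians $\Lambda_b$ approach the compact set
$$\mathcal Z=\{\Lambda\in\mathrm{Lag}\mid H_{\ge s}\subset\Lambda\subset H_{\ge-s}\}.$$

Let $\widetilde{\mathcal T}\to T^\circ\times T_Y$ be the covering obtained by pulling back $q$. The assignment $(b,u)\mapsto(b,\Lambda_b,u)$ defines a continuous map
$$\tilde q\colon\widetilde{\mathcal T}\to T\times\mathrm{Lag}\times T_Y.$$
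Identify $\mathcal Z$ with $\{0\}\times\mathcal Z\times\{0\}$. By the preceding paragraph, the neighbourhoods of $\mathcal Z$ and those of $0\in T\times T_Y$ have mutually cofinal preimages in $\widetilde{\mathcal T}$. Since $\mathcal Z$ is compact, it follows that
$$\mathcal H^i(Rq_*F)_0=H^i(\mathcal Z,R\tilde q_*F).$$
It suffices to show that the stalks of $R\tilde q_*F$ along $\mathcal Z$ vanish in degrees at most $n$.

Let $\Lambda_\infty\in\mathcal Z$ and $E=\Lambda_\infty\cap\Lambda_0'$. The pair $(\Lambda_\infty,\Lambda'_0)$ is Fredholm. By (3.4),
$$H^0(Y,\theta(-sy))\subset E\subset H^0(Y,\theta).$$
So $m=\dim E$ is at least $n$, and the Gaussian map is injective on $\Lambda^2E$. By Lemma 3.1, the map $(\Lambda,u)\mapsto\Psi(\Lambda,\Lambda_u')\in\mathrm{Skew}_m$ is a submersion in the variable $u$ near $(\Lambda_\infty,0)$. For a suitable linear projection $u'$ of $u$, the functions $(b,\Lambda,u',\Psi)$ are thus local coordinates near $(0,\Lambda_\infty,0)$.

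Take a product neighbourhood in these coordinates whose last factor is a ball $\mathbb B$. Its preimage under $\tilde q$ has the form $O\times\mathbb B$, and there $h$ is the corank of $\Psi$. Each $\{o\}\times\mathbb B$ is holomorphic, and it is transverse at $0$ by (3.2). So the preimage is a box of size $m$, possibly empty. The hypothesis on $F$ gives the required vanishing. ∎

## 4 Proof of Theorem 1.5

In this section $a\ge2$ is arbitrary. Let $V_{\gamma,k}\subset\overline{\mathcal M}_{\gamma,k}$ be the complement of the divisor of curves with a tail of genus $a$. Define
$$\gamma_0=2,\qquad\gamma_{i+1}=\gamma_i+(3i+1)(a+2).$$

**Proposition 4.1.** *If $\gamma\ge\gamma_i$, then $\nu(V_{\gamma,k})\ge i$ for all $k$.*

The proof detects classes on boundary strata, in the spirit of Arbarello and Cornalba [AC].

*Proof.* The case $i=0$ is trivial. Assume the statement for $i$. Call a complex on $\overline{\mathcal M}_{\gamma,k}$ *good* if it is admissible and its stalks vanish outside $V_{\gamma,k}$. By (A2), admissible complexes on $V_{\gamma,k}$ extend by zero to good complexes. Good complexes remain good under pull-back along maps which glue marked points together or attach fixed curves.

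Let $K$ be good, and suppose that $0\ne\xi\in H^i(\overline{\mathcal M}_{\gamma,k},K)$. We must show that $\gamma<\gamma_{i+1}$.

**Step 1.** *If $\gamma>\gamma_i+i$, then $\xi$ has non-zero pull-back to $\overline{\mathcal M}_{\gamma-1,k+2}$.*

Let $\mathcal N_p$ be the stack of curves together with a set $E$ of $p$ nodes whose normalization leaves the curve connected. It is the quotient of $\overline{\mathcal M}_{\gamma-p,k+2p}$ by a finite group, and it is finite over $\overline{\mathcal M}_{\gamma,k}$. Let $C^p$ be the direct image of the rank one local system $\Lambda^p\mathbb Z^E$. Alternating sums of restriction maps make $C^\bullet$ a complex, with $C^0=\mathbb Z$.

Consider a curve whose dual graph has first Betti number $b_1$. The permitted sets $E$ are the independent sets of the cographic matroid, which has rank $b_1$. The stalk of $C^\bullet$ is the augmented cochain complex of the independence complex, graded by $|E|$. Its cohomology is free and concentrated in degree $b_1$, since independence complexes are shellable [Bj].

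The genera of the normalized components add up to $\gamma-b_1$. By Proposition 2.5, the compactly supported cohomology of $C^\bullet\otimes K$ on the corresponding stratum vanishes in degrees below $b_1+(\gamma-b_1)/2$. This number is at least $\gamma/2$, which exceeds $i$ because $\gamma_i\ge i$. Hence $H^i(\overline{\mathcal M}_{\gamma,k},C^\bullet\otimes K)=0$.

In the spectral sequence with $E_1^{p,l}=H^l(C^p\otimes K)$, the induction hypothesis gives $E_1^{p,l}=0$ for $l<i$ and $p\le i+1$. All terms with $l<0$ vanish as well. The class $\xi\in E_1^{0,i}$ cannot survive, and only $d_1$ can be non-zero on it. So $\xi$ is non-zero on $\mathcal N_1$. It stays non-zero on the double covering $\overline{\mathcal M}_{\gamma-1,k+2}$ by Hochschild–Serre, since the lower cohomology vanishes there.

**Step 2.** *If $\gamma\ge\gamma_i$ and $k\ge3i+2$, then $\xi$ has non-zero pull-back along a map $\overline{\mathcal M}_{\gamma,k'}\to\overline{\mathcal M}_{\gamma,k}$, with $k'<k$, which attaches a fixed curve of genus $0$.*

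Let $R$ be the union of the boundary divisors
$$D_I\cong\overline{\mathcal M}_{\gamma,k-|I|+1}\times\overline{\mathcal M}_{0,|I|+1},\qquad I\subset\{1,\dots,k\},\quad |I|\ge2.$$
Let $f\colon\overline{\mathcal M}_{\gamma,k}\setminus R\to\overline{\mathcal M}_\gamma$ be the forgetful map. By the two parts of (A2), the complex $Rf_!K$ is admissible.

Consider the fibre of $f$ over a curve $X$ with at most $i$ nodes, and hence at most $i+1$ components. Its points arise by inserting chains of rational curves at nodes of $X$. Stratify the fibre by recording, for each marked point, the node or the component of the smooth locus of $X$ over which it lies. Each stratum is a product of at most $2i+1$ factors of two kinds:

* a configuration space of $l\ge1$ points on a smooth connected curve;
* the open subset of $\overline{\mathcal M}_{0,l+2}$ of chains joining the last two marked points, with $l\geq1$.

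The numbers $l$ add up to $k$. In either case, forgetting one of the $l$ points is affine of relative dimension one when $l\ge2$. For chains, this is because the remaining $l-1$ points meet every component of the stabilized chain, and thus form a relatively ample divisor. By Lemma 2.4(b), each stratum has $\nu\ge k-(2i+1)>i$.

The stalk of $Rf_!K$ at $X$ therefore vanishes in degrees at most $i$. Curves with more than $i$ nodes have codimension $i+1$, so by (A4) the same holds everywhere. It follows that $H^i_c(\overline{\mathcal M}_{\gamma,k}\setminus R,K)=0$, and $\xi$ is non-zero on $R$.

Every non-empty intersection of divisors $D_I$ is a product of some $\overline{\mathcal M}_{\gamma,k'}$ with moduli spaces of genus $0$. By induction and Lemma 2.4(d), it has no cohomology with coefficients in $K$ below degree $i$. The Mayer–Vietoris spectral sequence shows that $\xi$ is non-zero on some $D_I$. A further application of Lemma 2.4(d) completes the step.

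**Step 3.** Suppose that $\gamma\ge\gamma_{i+1}$. Apply Step 1 repeatedly, and then Step 2 repeatedly. We obtain a map
$$\iota\colon\overline{\mathcal M}_{\gamma',k'}\to\overline{\mathcal M}_{\gamma,k},\qquad\gamma'=\gamma_i+i,\quad k'\le3i+1,$$
with $\iota^*\xi\ne0$. It glues some pairs of marked points and attaches at most $k'$ fixed connected stable curves. If all these curves had arithmetic genus at most $a$, then
$$\gamma\le\gamma'+k'+k'a<\gamma_{i+1}.$$
So one of them has genus $\gamma''>a$.

Letting this curve vary, we factor $\iota$ through a gluing map defined on $\overline{\mathcal M}_{\gamma',k'}\times\overline{\mathcal M}_{\gamma'',k''}$. The pull-back of $K$ vanishes outside $V_{\gamma',k'}\times V_{\gamma'',k''}$. Since $\gamma''>a$, the complement of $V_{\gamma'',k''}$ is non-empty. By induction and Lemma 2.4(e), the product has no cohomology in degree $i$. This contradicts $\iota^*\xi\ne0$. ∎

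*Proof of Theorem 1.5.* It suffices to prove $\nu(\overline{\mathcal S}_\gamma\setminus G)\ge n$. Since $\gamma>2a$, distinct tails of genus $a$ are disjoint. Let $\Sigma_j\subset\overline{\mathcal S}_\gamma\setminus G$ be the reduced locus of curves with exactly $j$ such tails. Locally it is a coordinate subspace of a chart, so it is an orbifold.

Ordering the tails gives a finite Galois covering $\Sigma_j'$ of $\Sigma_j$. Cutting them off gives a proper quasi-finite morphism
$$\Sigma_j'\to V_{\gamma-ja,j}\times\big(\overline{\mathcal S}_{a,1}\setminus\{Y^+,Y^-\}\big)^j$$
between orbifolds of equal dimension. We have removed a point from each component of $\overline{\mathcal S}_{a,1}$. So Lemma 2.4 gives
$$\nu(\Sigma_j)\ge\nu(V_{\gamma-ja,j})+j.$$
For $j\ge n$, this is at least $n$. For $j<n$, it is at least $n$ by Proposition 4.1, because
$$\gamma_n+(n-1)a=2+\tfrac12n(3n-1)(a+2)+(n-1)a\le2n^2(a+2)\le\gamma.$$
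Lemma 2.4(a) finishes the proof. ∎

## 5 Proofs of Theorems 1.1 and 1.3 and of Corollary 1.4

Let $n\ge2$ and $\gamma\ge72(n+1)^4$, and choose $a$ as in (3.1). Then $a+2\le36(n+1)^2$, so Theorem 1.5 applies with $n+1$ in place of $n$. Applying it to $Rq_*F$ and using Proposition 3.4, we obtain the following local-to-global principle.

**Proposition 5.1.** *Let $F$ be an admissible complex on $\mathcal T$. If $F$ has no cohomology in degrees at most $n$ on any box of size at least $n$, then $H^i(\mathcal T,F)=0$ for $i\le n$.* ∎

*Proof of Theorem 1.3.* Put $U=\mathcal T^{\le r}$, and let $j\colon U\to\mathcal T$ be the inclusion. By Lemma 2.1, the set $U$ is non-empty and connected. By Lemmas 2.2 and 2.3, we must show that $\Phi\colon U\to\mathcal A^{\le r}$ is $n$-connected.

**Step 1: homology.** Let $\mathcal L$ be a local system on $\mathcal A^{\le r}$, and let $\mathrm{pr}\colon\mathcal T\times\mathcal A^{\le r}\to\mathcal T$ be the projection. Pull-back along $(j,\Phi)$ defines a distinguished triangle
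$$F\to R\,\mathrm{pr}_*\mathcal L\to Rj_*\Phi^*\mathcal L\to F[1].$$
The middle term has constant cohomology sheaves in non-negative degrees, so $F$ is admissible by (A1).

On a box of size $m\ge n$, the complex $F$ computes the relative cohomology of
$$O\times\mathbb B^{\le r}\to O\times\mathcal A^{\le r}.$$
This is a map over $O$ which is $2m$-connected on each fibre, by Lemma 2.3. Hence Proposition 5.1 applies.

Since $\mathcal T$ is contractible, $H^*(\mathcal T,F)$ is the relative cohomology of $\Phi$ with coefficients in $\mathcal L$. It thus vanishes in degrees at most $n$. Applying this to $\mathrm{Hom}(\mathcal L,\mathbb Q/\mathbb Z)$, we obtain the same vanishing for relative homology with arbitrary local coefficients. By the relative Hurewicz theorem, it remains to show that $\Phi$ is an isomorphism on fundamental groups.

**Step 2: fundamental groups.** If $r\ge1$, the complement of $U$ has codimension at least $2$ by Lemma 2.1. The same holds for $\mathrm{Skew}_m^{\le r}\subset\mathrm{Skew}_m$. So both $U$ and $\mathcal A^{\le r}$ are simply connected.

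Let $r=0$. Then $\mathcal T\setminus U$ is the theta-null divisor. Let $\mathcal L$ be the local system on $U$ with stalks $\mathbb Z[\pi_1(U,x)]$, on which paths act by conjugation. The sheaf $j_!\mathcal L$ is admissible by the Artin–Grothendieck theorem. On a box, it is locally constant along the open rays of $\mathbb B$ and vanishes on $O\times\{0\}$. Radial contraction shows that it has no cohomology there; see [KS, Section 3.7]. Proposition 5.1 gives $H^1(\mathcal T,j_!\mathcal L)=0$. The set $\{h\ge4\}$ has codimension at least $3$ by Lemma 2.1, so (2.2) yields
$$H^1(\mathcal T^{\le2},j_!\mathcal L)=0.$$

Near each point of the smooth hypersurface $\{h=2\}$, the small positive meridian defines a flat section of $\mathcal L$. These germs form a section of $j_*\mathcal L/j_!\mathcal L$ over $\mathcal T^{\le2}$. By the vanishing just proved, they come from one flat section over $U$. Hence all positive meridians, joined to the base point by arbitrary paths, represent the same element of $\pi_1(U)$.

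The meridians generate $\pi_1(U)$ because $\mathcal T$ is simply connected. So $\pi_1(U)$ is cyclic. Since $\pi_1(\mathcal A^{\le0})=\mathbb Z$, and $\Phi$ is an isomorphism on $H_1$ by Step 1, it is an isomorphism on $\pi_1$. ∎

*Proof of Theorem 1.1.* Polar decomposition gives
$$\mathrm{Skew}_{2k}^{\le0}\simeq \mathrm U(2k)/\mathrm{Sp}(k)$$
and
$$\mathrm{Skew}_{2k+1}^{\le1}\simeq \mathrm U(2k+1)/(\mathrm{Sp}(k)\times \mathrm U(1))\cong \mathrm{SU}(2k+1)/\mathrm{Sp}(k).$$
Apply Theorem 1.3 with $r=0$ and $r=1$. ∎

*Proof of Corollary 1.4.* (a) Consider a proper closed analytic subset of a contractible complex manifold, and let $c$ be the least codimension of its components. The first non-zero reduced homology group of the complement lies in degree $2c-1$. It is freely generated by the irreducible components of codimension $c$.

For large $m\equiv r\bmod2$, the matrices of corank at least $r$ form an irreducible subvariety of $\mathrm{Skew}_m$ of codimension $\binom r2$. Apply Theorem 1.3 to $r-2$, with $n=r(r-1)$. It shows that the first non-zero reduced homology group of $\mathcal T^{\le r-2}$ is $\mathbb Z$, in degree $r(r-1)-1$. Thus $\{h\ge r\}$ has exactly one component of codimension $\binom r2$ and none of smaller codimension. By Harris' bound [Ha], it has none of larger codimension. The assertion for $\mathcal S_\gamma$ follows by passing to the quotient.

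(b) Let $\mathcal G$ be the group of spin diffeomorphisms of $M$, where $\alpha(M)=0$. The Borel construction $\mathcal R_{\rm inv}(M)/\!/\mathcal G$ has the rational cohomology of the complement of the theta-null divisor. The family index $B\mathcal G\to\Omega_0^{\infty+2}\mathrm{KO}\simeq \mathrm{SO}/\mathrm U$ is canonically null-homotopic on it. This gives a map
$$\mathcal R_{\rm inv}(M)/\!/\mathcal G\to\operatorname{hofib}(B\mathcal G\to \mathrm{SO}/\mathrm U)$$
over $B\mathcal G$, which is the index difference on fibres; see [BERW, Section 3]. By Theorem 1.1, it is $n$-connected.

By [Har, Ga], we have $H^*(B\mathcal G;\mathbb Q)=\mathbb Q[\kappa_1,\kappa_2,\dots]$ in a range linear in $\gamma$, which here includes all degrees up to $n+2$. The space $\mathrm{SO}/\mathrm U$ is simply connected, with rational cohomology $\mathbb Q[\mathrm{ch}_1,\mathrm{ch}_3,\dots]$. By the family index theorem, $\mathrm{ch}_{2i-1}$ pulls back to $\kappa_{2i-1}$ times the coefficient of $x^{2i}$ in $(x/2)/\sinh(x/2)$. This coefficient is non-zero. In degrees less than $n$, the cohomology of the homotopy fibre is therefore the homology of the Koszul complex on $\kappa_1,\kappa_3,\dots$, which is $\mathbb Q[\kappa_2,\kappa_4,\dots]$. ∎
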